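\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\def\bbC{\mathbb{C}}
\def\bbZ{\mathbb{Z}}
\def\cX{\mathcal{X}}
\def\Xirr{\mathcal{X}^{\rm irr}}
\def\tG{\widetilde{\Gamma}}
\def\ft{\mathfrak{t}}
\def\Hom{\mathrm{Hom}}
\def\Out{\mathrm{Out}}
\def\SU{\mathrm{SU}}
\def\SO{\mathrm{SO}}
\def\Sp{\mathrm{Sp}}
\def\Spin{\mathrm{Spin}}
\def\SL{\mathrm{SL}}
\def\la{\langle}
\def\ra{\rangle}
\def\i{{\rm i}}

\title{Simple Currents and Langlands Duality:\\ flat connections on spherical space forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $N(\Gamma,G)$ be the number of conjugacy classes of homomorphisms from a finite group $\Gamma$ to a compact connected Lie group $G$. On the basis of S-duality, Kojima and Tachikawa conjectured that for $\Gamma\subset\SU(2)$ this number is unchanged when $G$ is replaced by its Langlands dual, and they verified this for some families of classical groups. We prove the conjecture for all $G$, together with its refinement by discrete fluxes, and we allow $\Gamma$ to be the fundamental group of any spherical 3-manifold. The equality lifts to an isomorphism of equivariant cohomology groups. It also holds for many groups which do not act freely on $S^3$, including all those acting freely on a sphere of dimension $4j+1$. The proof treats homomorphisms as if they were the primaries of a Verlinde ring, with the centre of $G$ acting by simple currents, and constructs an $S$-matrix for them.
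\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction}

Let $H$ be a compact, simple, simply-connected Lie group with centre $Z$, and suppose for the moment that it is simply laced. The level $k$ \textit{primaries} of the loop group $LH$, which form the preferred basis of its Verlinde ring, can be identified with the conjugacy classes of those $h\in H$ whose $k$th power is central. Freed--Hopkins--Teleman \cite{FHT} accounted for the presence of conjugacy classes here, by showing that the Verlinde ring is a twisted $K$-group of $H$, equivariant for conjugation. Evans and Gannon \cite{EG} used that picture to study the groups $H/Z$. Their idea is that the \textit{simple currents} are just multiplication by the centre. Simple currents and outer automorphisms then act on a single space attached to $H$, and the data of each quotient can be extracted from those actions.

Besides being permuted by $Z$, the primaries are graded by their \textit{charge} $h^k\in Z$, and the modular matrix $S$ interchanges the permutation with the grading \cite{SY}. This familiar fact can be read as an instance of Langlands duality. The primaries of trivial charge are the classes of homomorphisms $\bbZ_k\to H$, while the simple-current orbits are the classes of homomorphisms $\bbZ_k\to H/Z$. So $S$ shows that these two sets have the same size.

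Write $N(\Gamma,G)=|\Hom(\Gamma,G)/G|$. When $\Gamma$ acts freely on $S^3$, this counts the flat $G$-connections on $S^3/\Gamma$, which label the ground states of $\mathcal N=4$ Yang--Mills theory there. S-duality led Kojima and Tachikawa \cite{KT} to conjecture that
\begin{equation}\label{KT}
N(\Gamma,G)=N(\Gamma,G^\vee)
\end{equation}
for every finite $\Gamma\subset\SU(2)$ and every compact connected simple $G$, where $G^\vee$ is the Langlands dual. The cyclic case was already known (compare \cite{Dj}). They proved \eqref{KT} for the pairs $(\SU(n),\mathrm{PU}(n))$ and $(\Sp(2r),\SO(2r+1))$, and for $(\mathrm{PSp}(2r),\Spin(2r+1))$ when $\Gamma$ is one of the three exceptional groups. They also formulated a refinement which keeps track of discrete electric and magnetic fluxes, and checked it in some cases. To our knowledge the conjecture has remained open in general for types $D_r$, $E_6$ and $E_7$, and for the spin groups of type $B_r$ with $\Gamma$ binary dihedral.

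In this paper we prove \eqref{KT} and its refinement for every compact connected $G$, simple or not, and for the fundamental group $\Gamma$ of every spherical 3-manifold. We also show that the equivariant cohomology of $\Hom(\Gamma,G)$, whose degree zero part has dimension $N(\Gamma,G)$, is invariant under duality. These are Theorems 2 and 3 below. Unexpectedly, three dimensions are not essential: \eqref{KT} also holds for every finite group acting freely on some $S^{4j+1}$, and for $\SL_2(q)$ with $q\neq9$ odd.

Our method is to let the centre act on conjugacy classes of homomorphisms, much as it acts on conjugacy classes of elements in \cite{EG}. No $K$-theory is needed for this. In section 2 we attach to $\Gamma$ and $G$ a finite set with simple currents and charges, and say what an $S$-matrix for it should be. In section 3 we solve the problem for tori, and reduce the general case to \textit{irreducible} homomorphisms into simple, simply-connected groups. The price of the reduction is that $S$ must commute with outer automorphisms. The gain is that irreducible homomorphisms are very scarce. Section 4 treats the generic families. For binary dihedral groups we find the primaries of a loop group again, now with $k+h^\vee$ determined by $\Gamma$. A short list of exceptional cases is left for section 5, and the theorems are deduced in section 6.

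Kojima and Tachikawa asked for a uniform proof. Ours is uniform in its reductions, but it does end with a finite check. It does not, however, use classifications of finite subgroups of exceptional groups such as \cite{Fr}. Passing to a minimal Levi subgroup is a standard device \cite{Se}, and the dimension count of section 5.3 is the one used for the icosahedral group in \cite{Lu}.

\section{Review and notation}

\subsection{Compact groups and their duals}

Write $e(x)=e^{2\pi\i x}$. By a \textit{pair} $(G,Y)$ we mean a compact connected Lie group $G$ with a finite central subgroup $Y$. Let $T=\ft/\Lambda$ be a maximal torus, $\exp:\ft\to T$ the quotient map, and $W$ the Weyl group. Then $Y=\Lambda_1/\Lambda$ for a lattice $\Lambda_1$. The \textit{dual pair} $(G',Y')$ has maximal torus $\ft^*/\Lambda_1^*$, has roots and coroots interchanged, and has $Y'=\Lambda^*/\Lambda_1^*$. Thus
$$G'=(G/Y)^\vee\,,\qquad G'/Y'=G^\vee\,,$$
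and $\la\exp\xi,\exp\eta\ra=e(\eta(\xi))$ is a perfect pairing between $Y$ and $Y'$. In particular $(G,1)$ is dual to $(G^\vee,1)$. If $Y_1\subseteq Y_2\subseteq Y$, then $(G/Y_1,Y_2/Y_1)$ is dual to $(G'/Y_2^\perp,Y_1^\perp/Y_2^\perp)$.

Let $\Out(G,Y)$ be the group of outer automorphisms of $G$ preserving $Y$. Regarding these as automorphisms of the based root datum and taking contragredients identifies $\Out(G,Y)$ with $\Out(G',Y')$.

The letter $H$ is reserved for a compact, simple, simply-connected group, and $Z$ for its centre. The dual of $(H,Z)$ is $(H',Z')$, where $H'$ is the simply-connected group with the dual root system and $Z'$ is its centre. Except in types $B_r$ and $C_r$ with $r\ge3$, we fix an isomorphism $H\simeq H'$ commuting with outer automorphisms. We write $Q\subseteq P$ for the root and weight lattices of $H$, $Q^\vee\subseteq P^\vee$ for the coroot and coweight lattices, and $\rho,\rho^\vee$ for the half-sums of positive roots and coroots.

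We will use the following standard facts; see \cite{Bou}, \cite[Ch.8]{Kac} and, for (iv), \cite{Ti}.
\begin{itemize}
\item[(i)] The centraliser of a torus in $G$ is connected, and so is the centraliser of an element of $H$.
\item[(ii)] An automorphism of a nonzero compact semisimple Lie algebra fixes a nonzero vector.
\item[(iii)] If $s\in H$ has semisimple centraliser, then the Dynkin diagram of the centraliser is obtained by deleting one node from the extended diagram of $H$. The order of $s$ modulo $Z$ is the mark of that node.
\item[(iv)] The normaliser of $T$ in $H$ contains a subgroup mapping onto $W$ with kernel an elementary abelian 2-group.
\end{itemize}
An element $\bar w\in W$ is \textit{elliptic} if it fixes no nonzero vector of $\ft$. In that case $s\mapsto s\,\bar w(s)^{-1}$ maps $T$ onto $T$, so all lifts of $\bar w$ to the normaliser of $T$ are conjugate under $T$.

\subsection{Space form groups}

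Throughout the paper, $\Gamma$ belongs to one of the following families.
\begin{itemize}
\item[($\Gamma$1)] $\la t,w:t^n=w^k=1,\ wtw^{-1}=t^a\ra$, where $\gcd(n,k(a-1))=1$, the order $d$ of $a$ modulo $n$ divides $k$, and $2d$ divides $k$ if $d$ is even. Here $n$ is necessarily odd.
\item[($\Gamma$2)] $\la t,w:wtw^{-1}=t^{-1},\ w^{2m}=t^n\ra$, with $n\ge2$ even and $m$ odd. This is the product of $\bbZ_m$ with the binary dihedral group of order $4n$.
\item[($\Gamma$3)] $Q_8\rtimes\bbZ_{3m}$ with $m$ odd, where a generator acts on the quaternion group $Q_8$ with order 3.
\item[($\Gamma$4)] $O^*\times\bbZ_m$ with $\gcd(m,6)=1$, where $O^*$ is the binary octahedral group.
\item[($\Gamma$5)] $\SL_2(q)\times\bbZ_m$, where $q\ne3,9$ is an odd prime power and $m$ is prime to $|\SL_2(q)|$.
\end{itemize}
The fundamental groups of spherical 3-manifolds are listed in \cite{Mi}, and all of them occur here. In particular, the cyclic groups and the binary dihedral groups of order $4n$ with $n$ odd lie in ($\Gamma$1), the binary tetrahedral group $\SL_2(3)$ lies in ($\Gamma$3), and the binary icosahedral group $\SL_2(5)$ lies in ($\Gamma$5).

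Family ($\Gamma$1) consists of the groups with cyclic Sylow subgroups in which every involution is central \cite[Ch.5]{Wo}. It contains every finite group acting freely on some $S^{4j+1}$. Indeed, such a group has cohomological period dividing $4j+2$, so its Sylow subgroups are cyclic, and its involutions are central by \cite{Mi}.

All of our groups have $H_2(\Gamma;\bbZ)=0$. In the first four families this is because the Sylow subgroups are cyclic or generalised quaternion, and for $\SL_2(q)$ it is due to Schur. So if $A$ denotes the abelianisation of $\Gamma$, then
\begin{equation}\label{H2}
H^1(\Gamma;Y)=\Hom(A,Y)\,,\qquad H^2(\Gamma;Y)=\mathrm{Ext}(A,Y)\,.
\end{equation}

We present $A$ as $F/F_0$, where $F=\bbZ^\ell$ and $F_0$ has as a basis the rows $f_1,\dots,f_\ell$ of a \textit{symmetric} matrix $R$. Outside ($\Gamma$2), $A$ is cyclic and we take $\ell=1$ and $R=|A|$. In ($\Gamma$2) we take $\ell=2$ and send the standard basis $e_1,e_2$ to $t,w$. Then $F_0=2\bbZ\times2m\bbZ$, and we take
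\begin{equation}\label{R}
R=\begin{pmatrix}m\pm1&2m\\2m&4m\end{pmatrix}
\end{equation}
with either sign. Its rows lie in $F_0$ and its determinant is $\pm4m$, as required.

Let $\tG=\Gamma\times_AF$ be the fibre product. It is a central extension of $\Gamma$ by $F_0$, and its abelianisation is $F$. Every character of $F_0$ extends to $F$, so the unitary irreducible representations (\textit{irreps}) of $\tG$ are those of $\Gamma$ multiplied by characters of $F$.

\subsection{Simple currents and charges}

For a pair $(G,Y)$, let $\cX(G,Y)$ be the set of $G$-conjugacy classes of homomorphisms $\phi:\tG\to G$ with $\phi(F_0)\subseteq Y$. This set is finite, since all such $\phi$ factor through one finite quotient of $\tG$. Note that $\cX(G,1)=\Hom(\Gamma,G)/G$. The \textit{charge} of $\phi$ is
$$o(\phi)=(\phi(f_1),\dots,\phi(f_\ell))\in Y^\ell\,.$$
The \textit{simple currents} $u\in Y^\ell=\Hom(F,Y)$ act on $\cX(G,Y)$ by pointwise multiplication, and $o(u\phi)=(Ru)\,o(\phi)$.

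We call $\phi$ \textit{irreducible} if the only vectors it fixes in the Lie algebra of $G$ are the central ones. The irreducible classes form a subset $\Xirr(G,Y)$, which is stable under the simple currents and under $\Out(G,Y)$. A homomorphism to $\SU(d)$ is irreducible iff it is an irrep. A homomorphism to $\SO(N)$ with $N\ge3$ (resp.\ to $\Sp(N)$) is irreducible iff it is a sum of pairwise inequivalent orthogonal (resp.\ symplectic) irreps, since these are the cases in which its centraliser is finite.

\medskip\noindent\textbf{Definition 1.} \textit{An} $S$-matrix \textit{for $\cX(G,Y)$ is an invertible matrix $(S_{x,y})$, indexed by $x\in\cX(G,Y)$ and $y\in\cX(G',Y')$, such that}
\begin{equation}\label{S}
S_{ux,y}=\la u,o(y)\ra\,S_{x,y}\,,\qquad S_{x,vy}=\la o(x),v\ra\,S_{x,y}
\end{equation}
\textit{for all $u\in Y^\ell$ and $v\in Y'^\ell$. An $S$-matrix for $\Xirr(G,Y)$ is defined in the same way. It is} equivariant \textit{if $S_{\sigma x,\sigma y}=S_{x,y}$ for all $\sigma\in\Out(G,Y)$.}\medskip

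The empty matrix is allowed, and the transpose of an $S$-matrix is an $S$-matrix for the dual pair. When $\Gamma=\bbZ_k$ and $H$ is simply laced, $\cX(H,Z)$ is the set of level $k$ primaries and \eqref{S} is the usual simple-current symmetry.

It will be convenient to have this in operator form. On functions $f$ on $\cX(G,Y)$, put $J_uf(x)=f(u^{-1}x)$, $Q_vf(x)=\la o(x),v\ra f(x)$ and $Sf(y)=\sum_xS_{x,y}f(x)$. With the same notation on the dual side, \eqref{S} reads
\begin{equation}\label{Sop}
SJ_u=Q_uS\,,\qquad SQ_v=J_v^{-1}S\,.
\end{equation}

\section{Reduction to simple groups}

This section shows that it is enough to find equivariant $S$-matrices for the sets $\Xirr(H,Z)$. As in \cite{EG}, the torus is the easiest case and is governed by dual lattices.

\subsection{Tori}

Let $G=\ft/\Lambda$ be a torus and $Y=\Lambda_1/\Lambda$. Every homomorphism is irreducible and factors through $F$, so
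$$\cX(G,Y)=R^{-1}\Lambda_1^\ell/\Lambda^\ell\,,\qquad\cX(G',Y')=R^{-1}(\Lambda^*)^\ell/(\Lambda_1^*)^\ell\,.$$
Put $S_{x,y}=e\big(\sum_{i,j}R_{ij}\,y_i(x_j)\big)$. Since $R$ is symmetric, the annihilator of $R^{-1}(\Lambda^*)^\ell$ under this pairing is $\Lambda^\ell$, and the annihilator of $R^{-1}\Lambda_1^\ell$ is $(\Lambda_1^*)^\ell$. So $S$ is the matrix of a perfect pairing of finite abelian groups, and is therefore invertible. It clearly satisfies \eqref{S} and is equivariant.

\subsection{Non-simply-connected groups}

Passing to a quotient amounts to restricting the charges and taking simple-current orbits.

\medskip\noindent\textbf{Proposition 1.} \textit{Let $(G,Y)$ be a pair and $Y_1\subseteq Y_2\subseteq Y$.}

\smallskip\noindent\textbf{(a)} \textit{Every homomorphism $\phi:\tG\to G/Y_1$ with $\phi(F_0)\subseteq Y_2/Y_1$ lifts to $G$, and}
\begin{equation}\label{quot}
\Xirr(G/Y_1,Y_2/Y_1)=\{x\in\Xirr(G,Y):o(x)\in Y_2^\ell\}/Y_1^\ell\,.
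\end{equation}

\noindent\textbf{(b)} \textit{If all the sets $\Xirr(H,Z)$ have equivariant $S$-matrices, then so does $\Xirr(G,Y)$ for every pair $(G,Y)$.}

\medskip\noindent\textit{Proof.} The homomorphism $\Gamma\to G/Y_2$ induced by $\phi$ defines a central extension of $\Gamma$ by $Y_2$. By \eqref{H2} this comes from an abelian extension of $A$, which splits when pulled back to $F$. Hence there is a homomorphism $\psi:\tG\to G$ which agrees with $\phi$ modulo $Y_2$. The ratio $\phi\psi^{-1}$ is a homomorphism $\tG\to Y_2/Y_1$. It factors through the free abelian group $F$, so it lifts to $Y_2$. Thus $\phi$ lifts, and its lifts form one orbit of $\Hom(F,Y_1)=Y_1^\ell$. Irreducibility depends only on the Lie algebra, so (a) follows.

By \eqref{quot}, the functions on $\Xirr(G/Y_1,Y_2/Y_1)$ are the functions on $\Xirr(G,Y)$ fixed by $J_u$ and $Q_v$ for all $u\in Y_1^\ell$ and $v\in(Y_2^\perp)^\ell$. By \eqref{Sop}, an $S$-matrix for $\Xirr(G,Y)$ maps these isomorphically onto the functions fixed by the corresponding $Q_u$ and $J_v$. By \eqref{quot} again, those are the functions on $\Xirr(G'/Y_2^\perp,Y_1^\perp/Y_2^\perp)$. The operators $J$ and $Q$ of the quotient pairs are restrictions of the original ones. So $S$ restricts to an $S$-matrix for $\Xirr(G/Y_1,Y_2/Y_1)$.

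Now let $(G,Y)$ be arbitrary, and let $U$ be the identity component of its centre. There is a canonical finite covering $G_0=U\times\prod_iH_i\to G$. Let $Y_1$ be its kernel and $Y_2$ the preimage of $Y$. For suitable $N$, both lie in $Y_0=U[N]\times\prod_iZ(H_i)$, where $U[N]$ is the $N$-torsion subgroup. The tensor product of the $S$-matrices of the factors is an $S$-matrix for $\Xirr(G_0,Y_0)$. We use the same matrix for isomorphic factors $H_i$, which makes sense by equivariance. The product is then also invariant under permutations of these factors. Every automorphism of $(G,Y)$ lifts to $(G_0,Y_0)$ and preserves $Y_1$ and $Y_2$. So the restriction to $\Xirr(G,Y)$ is equivariant. QED

\subsection{Levi subgroups}

For a set $I$ of simple roots of $G$, let $U_I\subseteq T$ be the identity component of their common kernel, and let $L_I$ be the centraliser of $U_I$. The centraliser of any torus is conjugate to some $L_I$, and $I$ is unique up to the action of $W$. The group
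$$W(I)=\{w\in W:wI=I\}\simeq N_G(L_I)/L_I$$
acts on $L_I$ by outer automorphisms and fixes $Y$ pointwise. The dual of $(L_I,Y)$ is $(L'_I,Y')$, where $L'_I$ is the corresponding subgroup of $G'$, and the two actions of $W(I)$ are contragredient.

\medskip\noindent\textbf{Proposition 2.} \textit{With $I$ running over representatives of the $W$-classes,}
\begin{equation}\label{levi}
\cX(G,Y)=\coprod_I\ \Xirr(L_I,Y)/W(I)\,.
\end{equation}
\textit{If each $\Xirr(L_I,Y)$ has an equivariant $S$-matrix, then $\cX(G,Y)$ has an $S$-matrix.}

\medskip\noindent\textit{Proof.} Let $K_\phi$ be the centraliser in $G$ of the image of $\phi$. Choose a maximal torus $U$ of $K_\phi$, and let $L$ be its centraliser in $G$. Then $L$ contains the image of $\phi$, and $K_\phi\cap L$ has identity component $U$. So $\phi$ is irreducible in $L$, and $U$ is the identity component of the centre of $L$. Conversely, if $\phi$ is irreducible in $L_I$, then $U_I$ is a maximal torus of $K_\phi$. Any two maximal tori of $K_\phi$ are conjugate in $K_\phi$. Hence the class of $\phi$ determines $I$ up to $W$, and two irreducible homomorphisms to $L_I$ are conjugate in $G$ iff they are conjugate under $N_G(L_I)$. This is \eqref{levi}.

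The decomposition respects simple currents and charges. An equivariant $S$-matrix for $\Xirr(L_I,Y)$ restricts to an isomorphism between the spaces of $W(I)$-invariant functions. The direct sum of these isomorphisms satisfies \eqref{Sop}. QED

\section{The generic families}

We now look for equivariant $S$-matrices for $\Xirr(H,Z)$. The three subsections describe three kinds of behaviour of the simple currents: they act freely, they act trivially, or they act as they do for a loop group.

\subsection{Centres of order prime to $|A|$}

Here the centre plays no real role, and the only issue is the interchange of types $B$ and $C$. For the binary tetrahedral and icosahedral groups, the total counts for that pair were compared in \cite{KT}.

\medskip\noindent\textbf{Proposition 3.} \textit{Let $\Gamma$ be in family} ($\Gamma$3), ($\Gamma$4) \textit{or} ($\Gamma$5). \textit{If $|Z|$ is prime to $|A|$, then $\Xirr(H,Z)$ has an equivariant $S$-matrix.}

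\medskip\noindent\textit{Proof.} Since $|\det R|=|A|$, the matrix $R$ acts invertibly on $Z^\ell$. So each class is uniquely of the form $ux$, with $u\in Z^\ell$ and $x\in\Xirr(H,1)$. Suppose that $\beta:\Xirr(H,1)\to\Xirr(H',1)$ is a bijection commuting with outer automorphisms. Then
$$S_{ux,vy}=\la Ru,v\ra\,\delta_{\beta(x),y}$$
is an equivariant $S$-matrix. When $H\simeq H'$ we take $\beta$ to be the identity.

This leaves $\Spin(2r+1)$ and $\Sp(2r)$, which have no outer automorphisms, so we need only count. Now $|A|$ is odd and $\Gamma$ is in ($\Gamma$3) or ($\Gamma$5). Every orthogonal representation of $\Gamma$ has determinant 1 and, by \eqref{H2}, lifts uniquely to the spin group. So we must show that
\begin{equation}\label{BC}
\hbox{odd part of}\ \prod_{V\ \rm orthogonal}(1+X^{\dim V})\ =\ X\prod_{V\ \rm symplectic}(1+X^{\dim V})\,,
\end{equation}
where $V$ runs over irreps of $\Gamma$.

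A self-dual irrep is trivial on central subgroups of odd order. It is therefore an irrep of $\SL_2(q)$, with $q=3$ in family ($\Gamma$3). The character table \cite{Bon} shows that a self-dual irrep of $\SL_2(q)$ is orthogonal or symplectic according as $-1$ acts by $+1$ or $-1$. The numbers of each kind are in Table 1.

$$\begin{array}{|l||c|c|c|c|c|c|}\hline
\hbox{dimension}&1&q&q+1&q-1&(q+1)/2&(q-1)/2\\ \hline\hline
q\equiv1\ (4),\ \hbox{orthogonal}&1&1&(q-5)/4&(q-1)/4&2&0\\ \hline
q\equiv1\ (4),\ \hbox{symplectic}&0&0&(q-1)/4&(q-1)/4&0&2\\ \hline
q\equiv3\ (4),\ \hbox{orthogonal}&1&1&(q-3)/4&(q-3)/4&0&0\\ \hline
q\equiv3\ (4),\ \hbox{symplectic}&0&0&(q-3)/4&(q+1)/4&0&0\\ \hline
\end{array}$$
\centerline{\textbf{Table 1.} The self-dual irreps of $\SL_2(q)$}\medskip

Cancel the factors of even degree common to both sides of \eqref{BC}. For $q\equiv3$ (mod 4), what remains is $X+X^q=X(1+X^{q-1})$. For $q\equiv1$ (mod 4), it is the statement that the odd part of $(1+X)(1+X^{(q+1)/2})^2(1+X^q)$ equals $X(1+X^{(q-1)/2})^2(1+X^{q+1})$. This holds because the terms using one of the four odd degrees sum to $X(1+X^{(q-1)/2})^2$, and those using three sum to $X^{q+1}$ times that. QED

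\subsection{Metacyclic groups}

The following observation serves for both this subsection and the next. Suppose that the image of an irreducible homomorphism to $H$ is generated by elements $t$ and $w$, and that $w$ normalises the centraliser $C$ of $t$. Then $w$ fixes no nonzero vector of the Lie algebra of $C$. By facts (i) and (ii), $C$ is a maximal torus, which we may take to be $T$. Thus \textit{$t$ is regular, and $w$ lifts an elliptic element $\bar w\in W$}. Conversely any such $t$ and $w$ have finite common centraliser. Note also, by (i), that an element of $T$ is regular iff its stabiliser in $W$ is trivial.

\medskip\noindent\textbf{Proposition 4.} \textit{For $\Gamma$ in family} ($\Gamma$1), \textit{every class in $\Xirr(H,Z)$ has trivial charge and is fixed by all simple currents. Moreover $\Xirr(H,Z)$ has an equivariant $S$-matrix.}

\medskip\noindent\textit{Proof.} Here $\tG=\bbZ_n\rtimes\bbZ$. A class is given by elements $t,w\in H$ with $t^n=1$ and $wtw^{-1}=t^a$, such that the charge $w^k$ is central. If it is irreducible, then $t\in T$ is regular, $\bar w$ is elliptic, and $\bar w(t)=t^a$. It follows that $t$ determines $\bar w$, and that $\bar w^d=1$.

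All lifts of $\bar w$ are conjugate under $T$. In particular $(t,w)$ is conjugate to $(t,uw)$ for $u\in Z$, and all lifts have the same order. By fact (iv) they satisfy $w^{2d}=1$, and if $d$ is odd they satisfy $w^d=1$. In either case $w^k=1$.

So \eqref{S} imposes no condition, and any equivariant bijection between $\Xirr(H,Z)$ and $\Xirr(H',Z')$ will do. When $H\simeq H'$ we use the identity. In general, we have identified $\Xirr(H,Z)$ with the set of free $W$-orbits of elements $t\in Q^\vee/nQ^\vee$ for which $at=\bar w(t)$ with $\bar w$ elliptic. Since $n$ is odd, in both types $B_r$ and $C_r$ the group $Q^\vee/nQ^\vee$ is $\bbZ_n^r$ with $W$ acting by signed permutations. This gives the bijection in the remaining case. QED

\subsection{Binary dihedral groups}

In family ($\Gamma$2) the irreducible classes turn out to be lattice points of an alcove, and the matrix we need is that of Kac--Peterson \cite{KP}.

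\medskip\noindent\textbf{Proposition 5.} \textit{Let $\Gamma$ be in family} ($\Gamma$2). \textit{If $-1\notin W$, then $\Xirr(H,Z)$ is empty. Otherwise it can be identified with the set of $x\in P^\vee$ such that $0<\alpha(x)<n$ for all positive roots $\alpha$, and}
\begin{equation}\label{KP}
S_{x,y}=\sum_{\sigma\in W}\det(\sigma)\,e\big(y(\sigma x)/n\big)
\end{equation}
\textit{is an equivariant $S$-matrix.}

\medskip\noindent\textit{Proof.} Write $t,w$ also for the elements $(t,e_1),(w,e_2)$ of $\tG$, and for their images in $H$. The elements
$$r_1=t^nw^{-2m}=ne_1-2me_2\,,\qquad r_2=wtw^{-1}t=2e_1$$
form a basis of $F_0$. So $\tG$ is generated by $t$ and $w$, subject only to $r_1$ and $r_2$ being central. A class in $\cX(H,Z)$ is thus given by $t,w\in H$ with $r_1,r_2\in Z$.

Suppose it is irreducible. Since $wtw^{-1}=r_2t^{-1}$, the element $w$ normalises the centraliser of $t$, and $w^2$ commutes with $t$. By section 4.2, $t\in T$ is regular and $\bar w$ is an elliptic involution. Hence $\bar w=-1$. It follows that $r_2=1$ in $H$, and that $z^2=1$ for all $z\in Z$.

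All lifts of $-1$ are conjugate under $T$. One of them lies in a principal $\SU(2)$, and so all have square equal to the central element $\exp\rho^\vee$. The irreducible classes therefore correspond to the $W$-orbits of regular $t$ with $t^n\in Z$. Each orbit contains a unique $t=\exp(x/n)$ with $x$ as in the statement.

The element $2e_1$ maps to 1, and $2me_2$ maps to $r_1^{-1}=\exp(x+\rho^\vee)$. So by \eqref{R}, for either sign,
$$o(x)=(\exp(x+\rho^\vee),1)\,,\qquad\hbox{and dually}\qquad o(y)=(\exp(y+\rho),1)\,.$$
A simple current $u=(\exp\xi,u_2)$ sends $(t,w)$ to $(t\exp\xi,u_2w)$, and $u_2$ has no effect on the class. The number of affine walls separating $x/n+\xi$ from $x/n$ is $\sum_{\alpha>0}|\alpha(\xi)|$, which is congruent to $2\rho(\xi)$ modulo 2. So the affine Weyl element returning $x/n+\xi$ to the alcove has determinant $e(\rho(\xi))$. The right side of \eqref{KP} is antisymmetric in $x$ under $W$ and periodic under $nQ^\vee$. Therefore
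$$S_{ux,y}=e(\rho(\xi))\,e(y(\xi))\,S_{x,y}=\la u,o(y)\ra\,S_{x,y}\,.$$
The other half of \eqref{S} follows by interchanging $H$ and $H'$.

Finally, $e(y(x)/n)$ is a perfect $W$-invariant pairing between $P^\vee/nQ^\vee$ and $P/nQ$. Its Fourier transform is an isomorphism between the spaces of $W$-antisymmetric functions, and \eqref{KP} is the matrix of that isomorphism. Diagram automorphisms normalise $W$ and preserve both alcoves, so $S$ is equivariant. QED\medskip

For example, take $H=E_7$, $n=20$ and $m=1$. Then $x-\rho^\vee$ runs over the six primaries of $E_7$ at level 2. Four of them have trivial charge, and the simple current has four orbits. So the binary dihedral group of order 80 has four irreducible classes in the simply-connected $E_7$, and four in the adjoint group.

\section{Exceptional cases}

Few cases are left. The set $\Xirr(\SU(d),Z)$ is empty unless $d$ is the dimension of an irrep of $\Gamma$, and the other $H$ have $|Z|\le4$. In family ($\Gamma$5) all these numbers are prime to $|A|=m$, so Proposition 3 suffices. In family ($\Gamma$4) the irreps have dimension at most 4 and $|A|=2m$, so there remain $\SU(2)$, $\SU(4)$, the symplectic and spin groups, and $E_7$. In family ($\Gamma$3) the irreps have dimension at most 3 and $|A|$ is odd, so there remain $\SU(3)$ and $E_6$.

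\subsection{The octahedral family in classical groups}

Let $\epsilon$ be the nontrivial linear character of $O^*$, and name the other irreps by their dimensions. The orthogonal irreps are $\mathbf1,\epsilon,\mathbf2_0,\mathbf3,\mathbf3\epsilon$. Here $\mathbf3$ is the rotation representation, and $\mathbf2_0$ factors through the symmetric group $\mathrm{Sym}_3$ and has determinant $\epsilon$. The symplectic irreps are $\mathbf2$, $\mathbf2\epsilon$ and $\mathbf4=\mathbf2\otimes\mathbf2_0$. Only $\mathbf2_0$ and $\mathbf4$ are unchanged by tensoring with $\epsilon$.

For $\Gamma=O^*\times\bbZ_m$ we have
$$\tG=\{(\gamma,j)\in O^*\times\bbZ:\epsilon(\gamma)=(-1)^j\}\,.$$
Put $c=(1,2)$, so that $F_0$ is generated by $c^m$. The irreps of $\tG$ are $V\otimes\zeta^j$ with $|\zeta|=1$, where $(V,\zeta)$ and $(V\epsilon,-\zeta)$ give the same irrep. Apart from the irreps of $O^*$, exactly two are self-dual. They are $\widetilde{\mathbf2}=\mathbf2_0\otimes\i^j$, which has determinant 1 and so is symplectic, and $\widetilde{\mathbf4}=\mathbf4\otimes\i^j=\mathbf2\otimes\widetilde{\mathbf2}$, which is orthogonal. On both of them $c$ acts by $-1$.

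\medskip\noindent\textbf{Proposition 6.} \textit{Let $\Gamma$ be in family} ($\Gamma$4), \textit{and let $H$ be $\SU(2)$, $\SU(4)$, $\Sp(2r)$ with $r\ge2$, or $\Spin(N)$ with $N\ge7$. The nonempty sets $\Xirr(H,Z)$ are those in Table 2. The last column gives equivariant $S$-matrices, where}
$$S_2=\begin{pmatrix}1&1\\1&-1\end{pmatrix}\,,\qquad S_3=\begin{pmatrix}1&1&1\\1&1&-1\\1&-1&0\end{pmatrix}\,.$$

$$\mbox{\small$\begin{array}{|c|c||c|c|c|c|}\hline
H&H'&\Xirr(H,Z)&\hbox{charges}&\hbox{action of }Z&S\\ \hline\hline
\SU(2)&\SU(2)&\mathbf2,\ \ \mathbf2\epsilon,\ \ \widetilde{\mathbf2}&1,1,-1&\mathbf2\leftrightarrow\mathbf2\epsilon&S_3\\ \hline
\SU(4)&\SU(4)&\mathbf4,\ \ \widetilde{\mathbf4}&1,-1&\hbox{transitive}&S_2\\ \hline
\Sp(4)&\Sp(4)&\mathbf4,\ \ \mathbf2+\mathbf2\epsilon&1,1&\hbox{trivial}&\hbox{id}\\ \hline
\Sp(6)&\Spin(7)&\mathbf2+\mathbf4,\ \ \mathbf2\epsilon+\mathbf4&1,1&\hbox{transitive}&S_2\\ \hline
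\Spin(7)&\Sp(6)&\epsilon+\mathbf3+\mathbf3\epsilon,\ \ \mathbf1+\epsilon+\mathbf2_0+\mathbf3&1,-1&\hbox{trivial}&S_2\\ \hline
\Spin(8)&\Spin(8)&\mathbf2_0+\mathbf3+\mathbf3\epsilon,\ \ \mathbf1+\epsilon+\mathbf3+\mathbf3\epsilon&1,1&\hbox{trivial}&\hbox{id}\\ \hline
\Sp(8)&\Spin(9)&\mathbf2+\mathbf2\epsilon+\mathbf4&1&\hbox{trivial}&1\\ \hline
\Spin(9)&\Sp(8)&\mathbf1+\mathbf2_0+\mathbf3+\mathbf3\epsilon&1&\hbox{trivial}&1\\ \hline
\end{array}$}$$
\centerline{\textbf{Table 2.} Irreducible classes for the octahedral family}

\medskip\noindent\textit{Proof.} The irrep $\mathbf4\otimes\zeta^j$ has determinant 1 iff $\zeta^4=1$, which gives the row for $\SU(4)$. In the symplectic and orthogonal cases, $c^m$ must act as a scalar, so $c$ has the same sign on every summand. The rows for $\SU(2)=\Sp(2)$ and the other symplectic groups are now immediate from section 2.3.

Consider $\Spin(N)$ with $N\ge7$. The vector representation $V$ of an irreducible class is a subrepresentation of $\mathbf1+\epsilon+\mathbf2_0+\mathbf3+\mathbf3\epsilon$ with determinant 1. Its complement has determinant $\epsilon$ and dimension at most 3, so it is one of $\epsilon$, $\mathbf2_0$, $\mathbf1+\epsilon$, $\mathbf1+\mathbf2_0$, $\mathbf3\epsilon$. This gives the five representations in the table. Each contains the odd-dimensional summand $\mathbf3$, so each determines a single $\SO(N)$-class.

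By Proposition 1(a), $V$ has two lifts $\tG\to\Spin(N)$, and they differ by $\epsilon$. In each case $V$ contains an even-dimensional subrepresentation of determinant $\epsilon$, namely $\mathbf2_0$ or $\mathbf3+\mathbf3\epsilon$. The volume element of this subspace lies in $\Spin(N)$, and its commutator with either lift is $\epsilon$. So the two lifts are conjugate, and a class is determined by $V$. The simple currents either fix $V$ or, for $N=8$, replace it by $V\epsilon\simeq V$. Hence they act trivially.

The charge lies in the kernel $\{\pm1\}$ of $\Spin(N)\to\SO(N)$. It is 1 iff the lift factors through $O^*$, that is, iff the Stiefel--Whitney class $w_2(V)\in H^2(O^*;\bbZ_2)$ vanishes. Let $b=w_1(\epsilon)$. Then $b^2\ne0$, because $\epsilon$ is not the square of a character. Up to degree 2, the total Stiefel--Whitney class of $\mathbf3$ is 1, since $\mathbf3$ lifts to $\SU(2)$. That of $\mathbf3\epsilon$ is therefore $(1+b)^3$. That of $\mathbf2_0$ is $1+b$, since the mod 2 cohomology of $\mathrm{Sym}_3$ is detected on a subgroup of order 2. So $\mathbf1+\epsilon+\mathbf2_0+\mathbf3$ has class $(1+b)^2$, and the other four representations have class $(1+b)^4$. This gives the charges.

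The matrices listed are invertible, and \eqref{S} can be read off from the table. For $\SU(4)$ we use $\la\i,-1\ra=-1$. Outer automorphisms occur only for $\SU(4)$, where they fix both classes, and for $\Spin(8)$, where $S$ is the identity. QED

\subsection{The tetrahedral family in $\SU(3)$}

In family ($\Gamma$3) we have $\tG=Q_8\rtimes\bbZ$. Let $g$ generate $\bbZ$ and put $c=g^3$, so that again $c$ is central and $F_0$ is generated by $c^m$. The 3-dimensional irreps are $\mathbf3\otimes\zeta^j$, where $\mathbf3$ is the rotation representation of the alternating group $\mathrm{Alt}_4$ and $j$ is the projection to $\bbZ$. The determinant is trivial iff $\zeta^3=1$, and then the irrep is equivalent to $\mathbf3$. So $\Xirr(\SU(3),Z)$ is the single class $\mathbf3$. Its charge is trivial, and $S=1$ is an equivariant $S$-matrix.

\subsection{The groups $E_6$ and $E_7$}

The rotation groups $\mathrm{Alt}_4$ and $\mathrm{Sym}_4$ are generated by elements $a_1,a_2,a_3$ with $a_1a_2a_3=1$, of orders $2,3,3$ and $2,3,4$ respectively. For any representation $V$ of either group $\Delta$,
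\begin{equation}\label{euler}
2\dim V^\Delta=\dim V^{a_1}+\dim V^{a_2}+\dim V^{a_3}-\dim V\,.
\end{equation}
To see this, triangulate $S^2$ with three orbits of vertices, having stabilisers $\la a_i\ra$, three free orbits of edges and two free orbits of faces. Both sides of \eqref{euler} are the Euler characteristic of $(C_*(S^2)\otimes V)^\Delta$.

\medskip\noindent\textbf{Proposition 7.} \textit{The set $\Xirr(E_6,Z)$ is empty in family} ($\Gamma$3), \textit{and $\Xirr(E_7,Z)$ is empty in family} ($\Gamma$4).

\medskip\noindent\textit{Proof.} Let $z$ be the central involution of $Q_8$ or $O^*$. Then $\Delta=\tG/\la z,c\ra$ is $\mathrm{Alt}_4$ or $\mathrm{Sym}_4$. Suppose $\phi$ is irreducible. Put $s=\phi(zc)$, and let $C$ be its centraliser. Since $m$ is odd, $s^m\in\phi(z)Z$. So both $\phi(z)$ and $\phi(c)$ are central in $C$, and the order of $s$ modulo $Z$ divides $2m$.

The group $C$ is connected and contains the image of $\phi$. Its centre is finite by irreducibility, so $C$ is semisimple. By Proposition 1(a), $\phi$ lifts to the universal cover of $C$, and it gives an irreducible class in each simple factor. By fact (iii), $C$ has type $E_6$, $A_1A_5$ or $A_2^3$ in the first case. In the second case $s$ cannot have order 3 or 4 modulo $Z$, so $C$ has type $E_7$, $A_1D_6$ or $A_7$.

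Factors $A_5$ and $A_7$ are impossible, because $\tG$ has no irreps of dimension 6 or 8. A factor $D_6$ is impossible by Proposition 6. If $C$ has type $A_2^3$, then by section 5.2 all three components of the lift are trivial on $z$ and $c$. Then $s=1$, which contradicts the definition of $C$.

Hence $C=H$, and $\Delta$ acts on the Lie algebra of $H$ by inner automorphisms with no nonzero fixed vector. For inner automorphisms of order dividing $2$ or $3$, the fixed subalgebra in $E_6$ has dimension at least $38$ or $24$ respectively. For order dividing $2$, $3$ or $4$, the fixed subalgebra in $E_7$ has dimension at least $63$, $43$ or $33$. These minima are tabulated in \cite{La}, and can also be read from the extended diagrams as in \cite[Ch.8]{Kac}. So the right side of \eqref{euler} is at least $38+24+24-78=8$ for $E_6$, and at least $63+43+33-133=6$ for $E_7$. This is a contradiction. QED

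\section{Langlands duality}

We can now assemble the pieces. As before, $\Gamma$ is any of the groups of section 2.2.

\subsection{Counting homomorphisms}

\noindent\textbf{Theorem 1.} \textit{For every pair $(G,Y)$, the set $\Xirr(G,Y)$ has an equivariant $S$-matrix, and $\cX(G,Y)$ has an $S$-matrix.}

\medskip\noindent\textit{Proof.} Sections 4 and 5 provide equivariant $S$-matrices for all the sets $\Xirr(H,Z)$. Apply Propositions 1(b) and 2. QED\medskip

The conjecture \eqref{KT} is the case $Y=1$. Because the proof respects the decomposition \eqref{levi}, it also compares the centralisers $K_\phi$ on the two sides. Write $\mathrm{or}$ for the local system on $BK_\phi$ given by the determinant of the adjoint representation of $K_\phi$.

\medskip\noindent\textbf{Theorem 2.} \textit{Let $G$ be any compact connected Lie group. Let $\Gamma$ be in one of the families} ($\Gamma$1)--($\Gamma$5), \textit{for instance a finite subgroup of $\SU(2)$ or the fundamental group of a spherical 3-manifold.}

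\smallskip\noindent\textbf{(a)} $N(\Gamma,G)=N(\Gamma,G^\vee)$.

\smallskip\noindent\textbf{(b)} \textit{There is an isomorphism of graded vector spaces}
$$H^*_G(\Hom(\Gamma,G);\bbC)\simeq H^*_{G^\vee}(\Hom(\Gamma,G^\vee);\bbC)\,.$$

\noindent\textbf{(c)} \textit{The graded vector space $\bigoplus_{\phi\in\Hom(\Gamma,G)/G}H^{*-\dim K_\phi}(BK_\phi;\mathrm{or})$ is isomorphic to the corresponding one for $G^\vee$.}

\medskip\noindent\textit{Proof.} An invertible matrix is square, so (a) is immediate from Theorem 1. That theorem also says that the permutation representation $M_I$ of $W(I)$ on $\Xirr(L_I,1)$ is isomorphic to its counterpart for $G^\vee$. Let $\mathfrak u_I$ be the complexified Lie algebra of $U_I$. Duality replaces it by $\mathfrak u_I^*$, which is an isomorphic representation of $W(I)$ because it is defined over the reals.

The space $\Hom(\Gamma,G)$ is a finite disjoint union of orbits $G/K_\phi$, so its equivariant cohomology is $\bigoplus_\phi H^*(BK_\phi;\bbC)$. Suppose $\phi$ is irreducible in $L_I$. Then $U_I$ is a maximal torus of $K_\phi$, and its normaliser $N_\phi$ in $K_\phi$ maps onto the stabiliser in $W(I)$ of the class of $\phi$. By Borel's theorem $H^*(BK_\phi;\bbC)=\bbC[\mathfrak u_I]^{N_\phi}$, with linear functions in degree 2. Summing over \eqref{levi} gives
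$$H^*_G(\Hom(\Gamma,G);\bbC)\simeq\bigoplus_I\big(M_I\otimes\bbC[\mathfrak u_I]\big)^{W(I)}\,,$$
and (b) follows.

For (c), let $\mathfrak k$ be the complexified Lie algebra of $K_\phi$. The product of its positive roots has degree $\dim\mathfrak k-\dim\mathfrak u_I$, and it transforms under $N_\phi$ by $\det(\mathfrak k/\mathfrak u_I)$. It divides every polynomial which is antisymmetric for the Weyl group of $\mathfrak k$. Multiplication by it therefore identifies $H^*(BK_\phi;\mathrm{or})=(\bbC[\mathfrak u_I]\otimes\det\mathfrak k)^{N_\phi}$ with $(\bbC[\mathfrak u_I]\otimes\det\mathfrak u_I)^{N_\phi}$. So the space in (c) is the sum over $I$ of $(M_I\otimes\bbC[\mathfrak u_I]\otimes\det\mathfrak u_I)^{W(I)}$, shifted in degree by $\dim\mathfrak u_I$. This too is unchanged by duality. QED

\subsection{Discrete fluxes}

Suppose now that $S^3/\Gamma$ is a spherical 3-manifold. For $\omega\in H^2(\Gamma;Y)$, choose a cocycle representing it. Let $\cX_\omega$ be the set of $G$-conjugacy classes of maps $f:\Gamma\to G$ with $f(\gamma)f(\gamma')=\omega(\gamma,\gamma')f(\gamma\gamma')$, and put
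$$V(G,Y)=\bigoplus_{\omega\in H^2(\Gamma;Y)}\bbC[\cX_\omega]\,.$$
The group $H^1(\Gamma;Y)$ acts on each $\cX_\omega$ by multiplication. An element $v\in H^1(\Gamma;Y')$ acts on $\bbC[\cX_\omega]$ by a scalar, namely its pairing with $\omega$ under Poincar\'e duality for $S^3/\Gamma$. The refined conjecture of \cite{KT} is that duality interchanges these two actions.

\medskip\noindent\textbf{Theorem 3.} \textit{For every spherical 3-manifold $S^3/\Gamma$ and every pair $(G,Y)$, the spaces $V(G,Y)$ and $V(G',Y')$ are isomorphic as representations of $H^1(\Gamma;Y)\times H^1(\Gamma;Y')$.}

\medskip\noindent\textit{Proof.} By \eqref{H2}, $H^1(\Gamma;Y)$ and $H^2(\Gamma;Y)$ are the kernel and cokernel of $R$ on $Y^\ell$. As an $H^1(\Gamma;Y)$-set, $\cX_\omega$ is the subset of $\cX(G,Y)$ with any fixed charge representing $\omega$. Let us first define the action of $v$ using the pairing $\la\,,\ra$ of $Y^\ell$ with $Y'^\ell$, in place of Poincar\'e duality. The character of $V(G,Y)$ is then
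$$\chi(u,v)=\sum_\omega\la\omega,v\ra\,\big|\{x\in\cX_\omega:ux=x\}\big|=|RY^\ell|^{-1}\,\mathrm{tr}(J_uQ_v)\,.$$
Let $\chi'(v,u)$ be the corresponding character of $V(G',Y')$. Since $R$ is symmetric, $|RY^\ell|=|RY'^\ell|$. So Theorem 1 and \eqref{Sop} give $\chi(u,v)=\chi'(v^{-1},u)$.

If $a$ is prime to $|A|$, then $v$ and $v^a$ have the same fixed points, and likewise $u$ and $u^a$. Hence $\chi(u,v)=\chi'(v,u)$, and both characters are unchanged when the pairing is raised to the power $a$.

It remains to show that the Poincar\'e pairing is such a power. We have $H^2(\Gamma;Y)=\widehat A\otimes Y$ and $H^1(\Gamma;Y')=\Hom(A,Y')$, so any nondegenerate symmetric form on $A$ defines a pairing between them. Our pairing comes from the form $R^{-1}$ modulo $\bbZ$. The Poincar\'e pairing comes, up to sign, from the linking form $\lambda$. When $A$ is cyclic, any two nondegenerate forms differ by a unit, and we are done.

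In family ($\Gamma$2), $A=\la t,w^m\ra\times\bbZ_m$ with $\la t,w^m\ra\simeq\bbZ_2^2$, and we need only match the forms on the first factor. The two factors of $\Gamma$ act on $S^3=\SU(2)$ by multiplication on opposite sides. Conjugation by a square root of $t$ in $\SU(2)$ normalises $\Gamma$, and on $A$ it sends $w^m$ to $tw^m$. So $\lambda(tw^m,tw^m)=\lambda(w^m,w^m)$, which forces $\lambda(t,t)=0$ and then $\lambda(t,w^m)=1/2$. The form $R^{-1}$ takes these same two values. Its value on $(w^m,w^m)$ is $m(m\pm1)/4$, which is $0$ for one choice of sign in \eqref{R} and $1/2$ for the other. Theorem 1 holds for both choices, so we may take the one which agrees with $\lambda$. QED

\section{Outlook and speculations}

We close with some questions which we have not settled.

S-duality gives no reason for \eqref{KT} to hold when $\Gamma$ does not act freely on $S^3$, yet most groups in families ($\Gamma$1) and ($\Gamma$5) do not. Some hypothesis is certainly needed. For $(G,G^\vee)=(\SU(2),\SO(3))$, the two counts are 4 and 5 when $\Gamma=\bbZ_2\times\bbZ_2$, and they are 2 and 3 when $\Gamma=\mathrm{Sym}_3$. By \cite{MTW}, a finite group acts freely on some sphere exactly when its subgroups of order $p^2$ and $2p$ are cyclic for all primes $p$, and these two examples are the smallest violations of the two conditions. This suggests that \eqref{KT} may hold for every group acting freely on a sphere. Section 3 still applies to such groups, so the question is again one about irreducible classes. The converse is false, as $\SL_2(25)$ shows.

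We have allowed twists by the centre, but $\Gamma$ has not been allowed to act on $G$ by outer automorphisms. In \cite{EG} the two kinds of diagram symmetry are treated side by side. The analogue here would be an equality $|H^1(\Gamma;G)|=|H^1(\Gamma;G^\vee)|$ for an action of $\Gamma$ on the based root datum. For tori and 3-manifold groups this follows from Tate duality, because the cohomology has period 4. In general we would expect the $S$-matrices of twisted affine algebras to take over the role of \eqref{KP}.

Langlands duality has also been conjectured for the skein modules of closed 3-manifolds \cite{Jo}, and for their cohomological Donaldson--Thomas invariants. For the latter see \cite{BDIKP}, where a decomposition over Levi subgroups similar to \eqref{levi} is established. Theorem 2(a) should be the spherical case of the first conjecture, and Theorem 2(c) that of the second. To make this precise one would have to compute the skein modules and compare orientation data, and we have done neither.

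Finally, our $S$-matrices involve choices. For simply-laced $H$, physics suggests a preferred one, which together with the diagonal matrix of Chern--Simons invariants would generate a projective action of $\SL_2(\bbZ)$. A direct geometric construction of that matrix might remove the need for Tables 1 and 2.

\end{document}
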